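# Generic blow-up of the quantum stress tensor at the Cauchy horizons of de Sitter black holes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hollands, Wald and Zahn proposed that quantum fields enforce strong cosmic censorship. In every Hadamard state, the stress tensor of a scalar field should diverge like $C/V^2$ at the Cauchy horizon $V=0$, with $C\ne0$ for generic black holes. The evidence for $C\neq0$ has been numerical. We prove it for each fixed positive field mass and almost every subextremal Reissner–Nordström–de Sitter black hole. For almost every subextremal Kerr–de Sitter black hole we prove it on the axis, and at almost every latitude when the field is classically stable. We continue $C$ meromorphically in the squared mass and find a pole at a negative value.

## 1. Introduction

### The problem

Consider the metric
$$g=-\frac{\Delta(dt-a\sin^2\theta\,d\varphi)^2}{\Xi^2\rho^2}+\rho^2\Big(\frac{dr^2}{\Delta}+\frac{d\theta^2}{\Delta_\theta}\Big)+\frac{\Delta_\theta\sin^2\theta\,((r^2+a^2)d\varphi-a\,dt)^2}{\Xi^2\rho^2},$$
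where $\Lambda>0$, $\rho^2=r^2+a^2\cos^2\theta$, $\Xi=1+\Lambda a^2/3$, $\Delta_\theta=1+\Lambda a^2\cos^2\theta/3$, and
$$\Delta=(r^2+a^2)(1-\Lambda r^2/3)-2Mr+Q^2 .$$
We treat two families: RNdS ($a=0$, $Q>0$) and KdS ($Q=0$, $a>0$). All black holes are subextremal, so $\Delta$ has positive roots $r_1<r_2<r_3$. The surface gravities are $\kappa_j=|\Delta'(r_j)|/(2\Xi(r_j^2+a^2))$. We call $(r_1:r_2:r_3)$ the *shape* of the black hole.

Let $\mathcal M=\mathbb R_{t_*}\times(r_1,\infty)\times S^2$ be the globally hyperbolic extension across the future event and cosmological horizons, with spacelike level sets of $t_*$ [HK]. In the interior $r_1<r<r_2$, put
$$dr_*=\frac{\Xi(r^2+a^2)}{\Delta}dr,\quad U=e^{\kappa_1(t-r_*)},\quad V=e^{-\kappa_1(t+r_*)},\quad \varphi_1=\varphi-\frac{at}{r_1^2+a^2}.$$
In these coordinates the metric extends analytically across $UV=0$ [B], and $UV\asymp r-r_1$. The Cauchy horizon is $\mathcal{CH}=\{V=0,\ U>0\}$. The null vector field
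$$L=\partial_r+\Xi\Delta^{-1}\big((r^2+a^2)\partial_t+a\partial_\varphi\big)$$
is smooth across $\mathcal{CH}$ and transversal to it.

We quantize the minimally coupled field $(\Box-\mu)\phi=0$, where $\mu$ is the squared mass. Call $\mu>0$ *stable* if no mode $e^{-i\sigma t_*}u$ with $\operatorname{Im}\sigma\ge0$ is a nonzero smooth solution on $\mathcal M$. On RNdS every $\mu>0$ is stable (see §6.1). On every KdS spacetime, every $\mu\in(0,\sqrt2\Lambda]$ is stable [H, Theorem 1.2].

The problem is to show that the renormalized flux $\langle T(L,L)\rangle$ generically diverges like $\Delta^{-2}$ at $\mathcal{CH}$.

### Previous results

Classical waves can have finite energy at $\mathcal{CH}$, by the regularity theorem of [HV] combined with the numerics of [C+]. Hollands, Wald and Zahn [HWZ] showed on RNdS that, when the spectral gap is large enough, the quantum flux is $C\Delta^{-2}$ plus weaker terms, with $C$ independent of the state. Hintz and Klein [HK] proved that the state-dependent part is weaker than $\Delta^{-2}$ on every mode-stable RNdS and KdS spacetime. Their conclusion about blow-up is explicitly conditional on $C\neq0$.

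The coefficient $C$ is an infinite sum of integrals of scattering data, with no definite sign. Its nonvanishing has been supported numerically [HWZ, HKZ, KSCH]. For $\Lambda=0$ there are further computations [ZLO, MQ] and a near-extremal expansion [ZO]. In two dimensions $C$ is explicit [MP, HWZ], and for the BTZ black hole it vanishes [DRS, HWZ]. I know of no earlier proof that $C\ne0$ on any four-dimensional RNdS or KdS spacetime.

### Results

**Theorem 1.** *Fix either family.*

*(a) For each black hole and each stable $\mu$, there is a continuous function $C(\cdot,\mu)$ on $[0,\pi]$ such that every Hadamard state $\Psi$ on $\mathcal M$ satisfies*
$$\Delta^2\langle T(L,L)\rangle_\Psi\longrightarrow C(\theta,\mu)\quad\text{locally uniformly at }\mathcal{CH}.\tag{1.1}$$
*The function $C(\theta,\cdot)$ is the restriction of a single meromorphic function on a neighbourhood of $\mathbb R$.*

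*(b) For every shape outside a Lebesgue null set, there is a finite set $\Theta\subset(0,\pi)$, empty for RNdS, with the following property. For $\theta\notin\Theta$, the function $C(\theta,\cdot)$ has finitely many zeros in each bounded interval.*

*(c) Along the axis of KdS, (1.1) holds with the same meromorphic function for every $\mu>0$, stable or not.*

**Corollary 2.** *Fix any $\mu>0$.*

1. *For almost every RNdS triple $(M,Q,\Lambda)$, the constant $C$ is nonzero.*
2. *For almost every KdS triple $(M,a,\Lambda)$, $C$ is nonzero on the axis. For almost every triple for which $\mu$ is stable, $C(\theta,\mu)\ne0$ for almost every $\theta$. Stability holds whenever $\Lambda\ge\mu/\sqrt2$.*

*In case 1 and in the stable part of case 2, for every Hadamard state, $\langle T(L,L)\rangle_\Psi$ fails to be integrable near every point of $\mathcal{CH}$.*

The state independence in (a) is due to [HWZ, HK]. The meromorphic continuation and the nonvanishing statements are new. We work on a fixed background. We do not identify the exceptional parameters, and we do not treat $\mu=0$ or $\Lambda=0$.

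### Method

A related mechanism appears in Drouot's proof of the Hawking effect [D], which builds on [FH]. In coordinates regular at the horizons, exponential decay reduces a wave to its radiation fields. Backward waves concentrate in the directions conormal to the horizons. The late-time state is therefore determined by the short-distance singularity of the initial state.

Like Drouot, we use exponential decay and the short-distance singularity at the two outer horizons (§3), and we use a radiation field at the inner horizon (§4). These arguments need no positivity of the state, which allows continuation to $\mu<0$ (§5). There the exterior has a growing mode. When its growth rate equals the blueshift rate $\kappa_1$, the continued coefficient generically has a pole (§6), so it cannot vanish identically.

## 2. Notation and quoted facts

### Separation of variables

Write
$$P=\rho^2(\Box-\mu)=\partial_r\Delta\partial_r+K^2/\Delta-\mu r^2-A,$$
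where $K=i\Xi((r^2+a^2)\partial_t+a\partial_\varphi)$ and
$$A=-\frac1{\sin\theta}\partial_\theta\Delta_\theta\sin\theta\,\partial_\theta-\frac{\Xi^2(a\sin^2\theta\,\partial_t+\partial_\varphi)^2}{\Delta_\theta\sin^2\theta}+\mu a^2\cos^2\theta .$$

Following [PV], *time translation* means the flow of $\partial_t+\Omega\partial_\varphi$. Here $\Omega=a/(r_\flat^2+a^2)$, and $r_\flat$ maximizes $\Delta$ on $(r_2,r_3)$. Frequencies $\sigma$ refer to this flow. On azimuthal number $m$ we thus have $K=\Xi((r^2+a^2)(\sigma+m\Omega)-am)$.

The operator $A(\sigma,\mu)$ is elliptic on $S^2$ and commutes with $P(\sigma,\mu)$ and $\partial_\varphi$. For real $(\sigma,\mu)$ and fixed $m$, it has simple eigenvalues $z_{lm}$, $l\geq0$. The normalized eigenfunctions are $S_{lm}(\theta)e^{im\varphi}$ with $S_{lm}$ real. Each $z_{lm}$ and $S_{lm}$ is holomorphic near $\mathbb R^2$.

The radial equation is
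$$(\Delta R')'+(K^2/\Delta-\mu r^2-z)R=0.\tag{2.1}$$
Put $K_j=K(r_j)$, $\eta_j=2K_j/|\Delta'(r_j)|$ and $\nu_j=-i\eta_j$. For $m=0$ and $\sigma=is$, this gives $\nu_j=s/\kappa_j$. With $x=(r-r_2)/(r_3-r_2)$, the Frobenius solutions are
$$R_j^\pm=|x-x_j|^{\pm\nu_j/2}\big(1+O(x-x_j)\big),$$
using the same power series on both sides of $r_j$. The functions $R_j^\pm/\Gamma(1\pm\nu_j)$ are entire in $(\sigma,\mu,z)$. For $j=2,3$, the solution $R_j^+$ gives a mode that is smooth across the future horizon $r=r_j$.

A bar denotes the substitution $(\sigma,m)\mapsto(-\sigma,-m)$, which exchanges $R_j^+$ and $R_j^-$. Define
$$R_3^+=\alpha R_2^-+\beta R_2^+\ \text{ on }(r_2,r_3),\qquad R_2^+=\mathfrak aR_1^-+\mathfrak bR_1^+\ \text{ on }(r_1,r_2).$$
Constancy of the Wronskian $\Delta(uv'-u'v)$ gives
$$\alpha\bar\alpha-\beta\bar\beta=K_3/K_2.\tag{2.2}$$
We abbreviate $\varrho=\beta/\alpha$, $c_j=\coth\pi\eta_j$ and $d_j=1/\sinh\pi\eta_j$.

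### The resolvent

Let $X=[r_-,r_+]\times S^2$ with $r_1<r_-<r_2$ and $r_+>r_3$. The following facts come from Vasy's theory [V]. Its hypotheses are verified in [HV] for RNdS and in [PV] for all subextremal KdS spacetimes.

* **(R1)** In the coordinates of $\mathcal M$, for $N$ large relative to $-\operatorname{Im}\sigma$, the operators $P(\sigma,\mu)$ form a holomorphic Fredholm family of index zero from $\{u\in H^N(X):P(0,0)u\in H^{N-1}\}$ to $H^{N-1}(X)$. Their kernels consist of smooth functions.
* **(R2)** Locally uniformly in $\mu\in\mathbb C$, there is $\gamma>0$ such that the inverse $\mathcal R(\sigma,\mu)$ exists and is polynomially bounded when $\operatorname{Im}\sigma\ge-\gamma$ and $|\sigma|$ is large.

The uniformity holds because $\mu$ enters neither the principal nor the subprincipal symbol. We call $\sigma$ a *resonance* if the kernel is nonzero. Stability is an open condition on $\mu$. For stable $\mu$, smooth solutions decay exponentially on $X$ with all derivatives, with bounds in terms of seminorms of their data.

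### Hadamard states

A prime on an operator means that it acts in the second variable of a kernel. Let $H$ be the symmetric Hadamard parametrix [KW, M]. It is built from the squared geodesic distance and from coefficients polynomial in $\mu$. We take a Borel sum, entire in $\mu$ and invariant under $\partial_t$ and $\partial_\varphi$, so that $PH$ and $P'H$ are smooth.

The two-point function of a Hadamard state is $w_\Psi+E/2$, where $w_\Psi$ is symmetric and $E$ is the commutator function. The difference $w_\Psi-H$ is smooth near the diagonal. By [R], the wave front set of $w_\Psi\pm E/2$ consists of pairs of nonzero null covectors on a common null geodesic. The first covector has positive frequency for $+$ and negative frequency for $-$.

Up to a function smooth across $\mathcal{CH}$, which includes all renormalization ambiguities,
$$\langle T(L,L)\rangle_\Psi=LL'(w_\Psi-H)\big|_{\rm diagonal}.$$

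## 3. The late-time two-point function

Let $\tau_s$ be simultaneous time translation in both variables, with generator $Z$. Let $H_0$ be $H$ multiplied by a symmetric invariant cutoff that equals $1$ near the diagonal.

**Lemma 3.1.** *For $\mu\in\mathbb C$ there is a symmetric bisolution $w_0$ on $\{t_*,t_*'>-1\}$, invariant under simultaneous axial rotation, such that:*

* *$w_0-H$ is smooth near the diagonal;*
* *$w_0$ is smooth at causally unrelated pairs;*
* *$Zw_0$ is smooth everywhere.*

*These smooth functions are entire in $\mu$. For real $\mu$, the difference $w_\Psi-w_0$ is smooth for every Hadamard state $\Psi$.*

*Proof.* We follow [FSW]. Let $w_0$ be the bisolution with the same Cauchy data as $H_0$ at $t_*=t_*'=-1$. It suffices to work on each cylinder $\mathbb R\times X$, whose lateral boundaries are spacelike outflow boundaries.

For some $\delta>0$, the cutoff equals $1$ near all causally related pairs with $|t_*-t_*'|\le\delta$. So $PH_0$ and $P'H_0$ are smooth in that slab. If $w_0-H_0$ has smooth data at $t_*=t_*'=s$, then solving the Cauchy problem in each variable shows that it is smooth for $t_*,t_*'\in[s,s+\delta]$. This step preserves entire dependence on $\mu$.

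By induction, $w_0-H_0$ is smooth near $\{t_*=t_*'\}$. Since $ZH_0=0$, the bisolution $Zw_0$ has smooth data and is therefore smooth. The same holds for $w_\Psi-w_0$.

Finally, the data of $w_0(\cdot,p')$ at time $t_*(p')$ split into a jointly smooth part and a part supported arbitrarily close to $p'$. Finite speed of propagation and symmetry give the second assertion. ∎

For stable $\mu$, the kernel $Zw_0$ decays exponentially in $t_*+t_*'$. Hence
$$w=\lim_{s\to\infty}\tau_s^*w_0=w_0+\int_0^\infty\tau_s^*Zw_0\,ds$$
defines a stationary symmetric bisolution on $\mathcal M$. It differs from each $w_\Psi$ by a smooth function.

For a stationary kernel, a hat denotes $\int e^{i\sigma(t-t')}(\cdot)\,d(t-t')$. Fix $r_0\in(r_1,r_2)$ and take $r_-<r_0$. The *data* of a kernel will now mean its $2\times2$ matrix of Cauchy data on $r=r'=r_0$.

**Proposition 3.2.** *For stable $\mu$, the data of $\widehat{w-H_0}$ equal*
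$$G_0+\operatorname{data}\big[\mathcal R(\sigma)G_1+\mathcal R'(-\sigma)G_2+\mathcal R(\sigma)\mathcal R'(-\sigma)G_3\big].\tag{3.1}$$
*The $G_i$ are smooth kernels, entire in $(\sigma,\mu)$. They decrease rapidly in $\sigma$ on horizontal strips, locally uniformly in $\mu$.*

*Proof.* Let $\chi(t_*)$ be smooth, equal to $0$ for $t_*\le0$ and to $1$ for $t_*\ge1$. Then
$$w=\int_{\mathbb R}\tau_s^*Z\big((\chi\otimes\chi)w_0\big)\,ds.$$
So $\hat w(\sigma)$ is the double Fourier transform of $Z((\chi\otimes\chi)w_0)$ at $(\sigma,-\sigma)$. With $\chi_T=\chi(\cdot-T)$, this kernel is
$$\vartheta w_0+(\chi_T\otimes\dot\chi)w_0+(\dot\chi\otimes\chi_T)w_0+(\chi\otimes\chi)Zw_0.$$
Here $\vartheta$ has compact support in both times, and $\int\tau_s^*\vartheta\,ds=1$ for $|t_*-t_*'|\le T-1$.

Distinct points of $\{r=r_0\}$ are causally unrelated. Hence $\int\tau_s^*(\vartheta w_0)\,ds-H_0$ has smooth data, compactly supported in $t-t'$. This gives $G_0$.

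Future causal curves starting near $r=r_0$ leave $X$ in bounded time. For large $T$, the second term is therefore smooth when its first argument is in $\mathbb R\times X$ and $r'$ is near $r_0$. Applying $P$ to it gives a smooth kernel compactly supported in both times. Let $G_1$ be the transform of that kernel. Define $G_2$ and $G_3$ in the same way, applying $P'$ to the third term and $PP'$ to the fourth. ∎

The next formula is the familiar mode expansion of the Unruh state [HWZ, KSCH]. We derive it for $w$ by a frequency-space method that resembles Drouot's blueshift argument. The continuation around the horizon goes back to [DR]; see also [VW].

**Proposition 3.3.** *Let $\mu$ be stable and $\sigma$ real. In the interior, $\hat w(\sigma)$ is diagonal in the angular eigenfunctions. When $\eta_2\eta_3\ne0$, its $(l,m)$ term is $S_{lm}(\theta)S_{lm}(\theta')e^{im(\varphi-\varphi')}$ times*
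$$\frac{\Xi^2}{4K_2}\Big\{\big[c_2\varrho\bar\varrho+c_3(1-\varrho\bar\varrho)\big]R_2^+\otimes R_2^-+c_2R_2^-\otimes R_2^++d_2\big[\varrho R_2^+\otimes R_2^++\bar\varrho R_2^-\otimes R_2^-\big]\Big\}.\tag{3.2}$$

*Proof.* Put $w^\pm=w\pm E/2$. Let $f$ be a test function in the interior, and let $f_s$ be its translate by time $s$ to the future. We first show that
$$u^\pm=\int_{\mathbb R}e^{-i\sigma s}\,w^\pm(\cdot,f_s)\,ds$$
converges in distributions, and that its wave front set has only positive (for $+$) or only negative (for $-$) frequencies.

As $s\to-\infty$, the integrand decays exponentially in $C^\infty$. Indeed, it is a late-time translate of the smooth solution $w^\pm(\cdot,f)$.

For large positive $s$, let $v_s$ be the advanced solution of $(\Box-\mu)v_s=f_s$. Since $\chi v_s$ has compact support,
$$w^\pm(\cdot,f_s)=-w^\pm(\cdot,[\Box,\chi]v_s).$$
The functions $[\Box,\chi]v_s$ have a common compact support. By duality with forward decay, they decay exponentially in a negative Sobolev space. So this part of the integral is $w^\pm$ applied to a compactly supported distribution. The claim now follows from the wave front set of $w^\pm$.

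Project onto one angular eigenfunction. Near $r_j$, $j=2,3$, a distributional radial solution in regular coordinates is a combination of three solutions. One is smooth and corresponds to $R_j^+$. The other two are $|r-r_j|^{i\eta_j}$ times an analytic function, restricted to one side of $r_j$, and correspond to $R_j^-$. No solution is supported at $r_j$, because $i\eta_j\notin\mathbb Z$.

Let $B_j$ be the coefficient of $R_j^-$ on the side $r_2<r<r_3$, and $\tilde B_j$ the coefficient on the other side. Positive frequency selects $(r-r_2+i0)^{i\eta_2}$ and $(r_3-r+i0)^{i\eta_3}$. Thus $u^\pm$ satisfies $\tilde B_j=e^{\mp\pi\eta_j}B_j$. Passing from $u^+-u^-$ to $u^++u^-$ therefore acts by
$$(B_j,\tilde B_j)\mapsto(c_jB_j-d_j\tilde B_j,\ d_jB_j-c_j\tilde B_j).\tag{3.3}$$

Let $N$ be the coefficient of $R_2^+$, which is the same on both sides of $r_2$. Every solution satisfies
$$\alpha N=\beta B_2+(\alpha\bar\alpha-\beta\bar\beta)B_3,$$
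and $\alpha\neq0$ by stability. The commutator $u^+-u^-$ vanishes for $r>r_3$. Between the horizons it is therefore a multiple of $R_3^-$, so $B_3=N/\bar\alpha$ and $B_2=\bar\varrho N$. By (3.3), its interior coefficients $(N,\tilde B_2)$ are sent to
$$\big([c_2\varrho\bar\varrho+c_3(1-\varrho\bar\varrho)]N-d_2\varrho\tilde B_2,\quad d_2\bar\varrho N-c_2\tilde B_2\big).$$

The canonical commutation relations on $r=\text{const}$ show that the radial part of $\hat E$ is
$$\frac{\Xi^2}{2K_2}\big(R_2^+\otimes R_2^--R_2^-\otimes R_2^+\big).$$
Applying the map above in the first variable gives the radial part of $2\hat w$. This is (3.2). ∎

## 4. The flux at the Cauchy horizon

Take $r_0$ close to $r_1$. Define $y$ by $\partial_y=\Delta\partial_r$ and $y(r_0)=0$. Then $y\to\infty$ at $r_1$, and $|\Delta|\asymp e^{-2ky}$ with $k=|\Delta'(r_1)|/2$. Also $\Delta L=\partial_y-iK$. The field equation at frequency $\sigma$ is
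$$\partial_y^2\phi+K^2\phi+|\Delta|(A+\mu r^2)\phi=0.\tag{4.1}$$
In this section $\mu$ lies in a bounded subset of $\mathbb C$. Operator bounds on $C^\infty(S^2)$ may lose finitely many derivatives and powers of $\langle\sigma\rangle$.

**Lemma 4.1.** *Let $\gamma>0$ be small and $|\operatorname{Im}\sigma|\le\gamma$. The propagator of (4.1) from $y'$ to $y$ is $O(e^{c\gamma(y-y')})$ for $y\ge y'$, and $O(e^{(k+c\gamma)(y'-y)})$ for $y\le y'$. The constant $c$ is independent of $\gamma$. The radiation field*
$$\mathcal S(\sigma,\mu)\big(\phi(0),\partial_y\phi(0)\big)=\lim_{y\to\infty}e^{i\int_0^yK}(\partial_y-iK)\phi$$
*exists with error $O(e^{-ky})$, and it is holomorphic in $(\sigma,\mu)$.*

*Proof.* Let $K_\circ$ and $A_\circ\geq0$ be the operators $K$ and $A$ at frequency $\operatorname{Re}\sigma$ and mass zero. Set
$$\mathcal E=\|\partial_y\phi\|^2+\|K_\circ\phi\|^2+\gamma^2\|\phi\|^2+|\Delta|\langle(A_\circ+1)\phi,\phi\rangle .$$
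The difference $K-K_\circ$ is a scalar of size $O(\gamma)$, and $A-A_\circ$ is controlled by $(A_\circ+1)^{1/2}$. The identity
$$\rho^2\partial_t=\big((r^2+a^2)\partial_t+a\partial_\varphi\big)-a\big(a\sin^2\theta\,\partial_t+\partial_\varphi\big)$$
gives $\|(\partial_yK_\circ)\phi\|\lesssim|\Delta|^{1/2}\mathcal E^{1/2}$. Since $\partial_y|\Delta|=-(2k+O(|\Delta|))|\Delta|$, we obtain
$$-\big(2k+c\gamma+c|\Delta|^{1/2}\big)\mathcal E\le\partial_y\mathcal E\le c\big(\gamma+|\Delta|^{1/2}\big)\mathcal E.$$
The function $|\Delta|^{1/2}$ is integrable in $y$. Gronwall's inequality and commutation with powers of $A$ give the propagator bounds.

Finally,
$$(\partial_y+iK)(\partial_y-iK)\phi=-i(\partial_yK)\phi-|\Delta|(A+\mu r^2)\phi=O(e^{-(2k-c\gamma)y}).$$
Integrating gives the limit. The convergence is locally uniform in $(\sigma,\mu)$, so the limit is holomorphic. ∎

The next lemma replaces the comparison state of [HWZ] by a bisolution that is holomorphic in $\mu$.

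**Lemma 4.2.** *If $r_0$ is close enough to $r_1$, there is a symmetric bisolution $w^\flat=H_1+f$ on $\{r_1<r,r'\le r_0\}$, invariant under $\partial_t$ and $\partial_\varphi$, with the following properties.*

* *$H_1$ is a cutoff of $H$, and $H_1-H_0$ has smooth data with compact support in $t-t'$, entire in $\mu$.*
* *$\hat f$ is smooth, holomorphic in $\mu$ and in $|\operatorname{Im}\sigma|<\gamma$, and rapidly decreasing in $\sigma$.*
* *$\Delta^2LL'f\to0$ uniformly on the diagonal as $r\to r_1$.*

*Proof.* Work in the closed wedges $U,V,U',V'\ge0$, with $UV,U'V'\le\delta\le\delta_1$. Let $\omega=(\theta,\varphi_1)$. Take a smooth $\zeta_0$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put
$$H_1=\zeta H,\qquad\zeta=\zeta_0(UV'/\delta_1)\,\zeta_0(U'V/\delta_1)\,\zeta_0(\operatorname{dist}(\omega,\omega')^2/\delta_1).$$
On the support of $\zeta$ we have $\max(U,U')\max(V,V')\le\delta_1$. An isometry $(U,V)\mapsto(e^sU,e^{-s}V)$ therefore makes all four coordinates at most $\sqrt{\delta_1}$. For small $\delta_1$ the two points then lie in a convex normal neighbourhood, so $H_1$ is well defined.

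Fix such a $\delta_1$. We claim that for small $\delta$, no null-related pair lies in $\operatorname{supp}d\zeta$. Otherwise, compactness would give such a pair with $UV=U'V'=0$. These points lie on the boundary of the past of the bifurcation sphere, where null-related points lie on a common generator. Then $\omega=\omega'$ and $UV'=U'V=0$, a contradiction. Choose $r_0$ accordingly.

It follows that $s_1=PH_1$, $s_2=P'H_1$ and $s_3=PP'H_1$ are smooth on the closed wedges. By invariance, they are bounded together with all derivatives along $U\partial_U$, $V\partial_V$ and the sphere, in both variables. They are supported in $|t-t'|\le c(1+y+y')$. Hence, for every $N$ and with all derivatives in $y,y'$ and the angles,
$$\hat s_i=O\big(\langle\sigma\rangle^{-N}e^{c\gamma(y+y')}\big).$$

Let $\mathcal D$ be the right inverse of $P(\sigma)$ given by Duhamel's formula from $y=\infty$. The source in (4.1) carries the factor $\Delta=O(e^{-2ky})$. By Lemma 4.1, $\mathcal D$ maps sources of size $O(e^{c\gamma y})$ to solutions of size $O(e^{-(2k-c\gamma)y})$. With $\mathcal D'$ taken at frequency $-\sigma$, define
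$$\hat f=-\mathcal D\hat s_1-\mathcal D'\hat s_2+\mathcal D\mathcal D'\hat s_3 .$$
Then $Pw^\flat=P'w^\flat=0$. At $y=y'$, the kernel $\hat f$ and its derivatives are $O(\langle\sigma\rangle^{-N}e^{-ky})$. This gives the last assertion. ∎

Let $G(\sigma,\mu)$ be the data of $\widehat{w-w^\flat}$, and define
$$F(\sigma,\mu,\theta)=\frac1{2\pi}\big[\mathcal S(\sigma,\mu)\,\mathcal S'(-\sigma,\mu)\,G(\sigma,\mu)\big](\omega,\omega).\tag{4.2}$$
Formula (3.1) and Lemma 4.2 extend $G$ and $F$ to all $\mu$ near any real $\mu_0$, and to $\sigma$ in a strip about $\mathbb R$. The extensions are holomorphic unless $\sigma$ or $-\sigma$ is a resonance. They decrease rapidly in $\sigma$, by (R2). Symmetry of the kernels makes $F$ even in $\sigma$.

**Proposition 4.3.** *For stable $\mu$, (1.1) holds with $C(\theta,\mu)=\int_{\mathbb R}F(\sigma,\mu,\theta)\,d\sigma$.*

*Proof.* Near the diagonal,
$$w_\Psi-H=(w_\Psi-w)+(w-w^\flat)+f.$$
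The last term contributes zero to the limit, by Lemma 4.2.

Apply Lemma 4.1 to the middle term. The factors $e^{i\int K}$ in the two variables combine to a simultaneous rotation, which fixes the kernel. So this term contributes $\int F\,d\sigma$.

The first term is a smooth bisolution whose data decay exponentially in both future time directions. Interior causal curves satisfy $|dt|\le|dr_*|+c|\Delta|^{-1/2}|dr|$, and the last term is integrable. If $U$ is bounded below, we may therefore cut off the data at sufficiently negative times. Take the Fourier transform in both times and move both contours to $\operatorname{Im}\sigma=-\gamma$, with $\gamma$ small. By Lemma 4.1, the contribution is $O(e^{-2\gamma(t+r_*)})=O(V^{2\gamma/\kappa_1})$, which tends to zero. ∎

As $r\to r_1$, the operator $\partial_y-iK$ annihilates the leading term of $R_1^+$ and multiplies that of $R_1^-$ by $-2iK_1$. So the operation in (4.2), applied to the $(l,m)$ term of $\hat w$, gives $S_{lm}(\theta)^2\,n_m(\sigma,\mu,z_{lm})$, where
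$$n_m=\frac{\Xi^2K_1^2}{2\pi K_2}\Big\{c_2(\mathfrak a\bar{\mathfrak a}+\mathfrak b\bar{\mathfrak b})+(c_3-c_2)\frac{K_3}{K_2}\frac{\mathfrak a\bar{\mathfrak a}}{\alpha\bar\alpha}+d_2\Big(\frac{\beta\mathfrak a\mathfrak b}{\alpha}+\frac{\bar\beta\bar{\mathfrak a}\bar{\mathfrak b}}{\bar\alpha}\Big)\Big\}.\tag{4.3}$$
We will use only finitely many of these terms at a time.

## 5. Continuation in the mass

**Proposition 5.1.** *The function $C$ extends meromorphically in $\mu$ to a neighbourhood of $\mathbb R$, with values in the continuous functions of $\theta\in[0,\pi]$. The coefficients of its principal parts are real analytic on $(0,\pi)$.*

*Proof.* **Step 1: collisions are isolated.** By (R1), the set $\mathcal Z$ of resonant pairs $(\sigma,\mu)$ is an analytic subset of $\mathbb C^2$. Consider the pairs for which both $\sigma$ and $-\sigma$ are resonances. One of these two frequencies lies in the closed upper half-plane. By (R2), this analytic set therefore projects properly to the $\mu$-plane. Its image is analytic by Remmert's theorem, and it omits the stable masses. Hence the image is discrete.

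Similarly, a fixed $\sigma$ with $\operatorname{Im}\sigma\ge0$ is a resonance for only a discrete set of $\mu$.

**Step 2: residue terms.** Let $(\sigma_0,\mu_0)\in\mathcal Z$, with $\mu_0$ real and $\operatorname{Im}\sigma_0\ge0$. Its *labels* are the finitely many joint eigenvalues $(m,z)$ of $(-i\partial_\varphi,A)$ on $\ker P(\sigma_0,\mu_0)$. Let $\Pi(\sigma,\mu)=\sum_m\Pi_m$ be the holomorphic finite-rank Riesz projection on $S^2$ that continues these eigenvalues.

The restriction of $P$ to the range of $1-\Pi$ is Fredholm. It has index zero, since it is invertible off $\mathcal Z$, and it is injective at $(\sigma_0,\mu_0)$. Hence $(1-\Pi)\mathcal R$ is holomorphic near that point. In particular, all labels of nearby resonances belong to $\Pi$. Define
$$F^\Pi(\sigma,\mu,\theta)=\sum_m\big[n_m(\sigma,\mu,A)\Pi_m\big](\omega,\omega).$$

Let $W^\pm$ be the Wronskian of $R_2^\pm/\Gamma(1\pm\nu_2)$ and $R_3^\pm/\Gamma(1\pm\nu_3)$. By (4.3), $n_m$ is an entire function divided by $e_m(\sigma)W^+W^-$, where $e_m$ is entire and vanishes only when some $\nu_j$ is an integer. Cramer's rule gives $F^\Pi=Y/(D_+D_-)$ with $Y$ holomorphic and
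$$D_+=\prod_m\det W^+(A)|_{\operatorname{ran}\Pi_m},\qquad D_-=\prod_me_m\det W^-(A)|_{\operatorname{ran}\Pi_m}.$$
Near $(\sigma_0,\mu_0)$, the zeros of $D_+$ are exactly the resonances. At a zero of $D_-$, either $-\sigma$ is a resonance or $\sigma=\sigma_0$. By Step 1, $D_+$ and $D_-$ have no common zero when $0<|\mu-\mu_0|\ll1$.

Let $J_{\sigma_0}(\theta,\mu)$ be the sum of the residues of $F^\Pi$ at the zeros of $D_+$ near $\sigma_0$. This function is meromorphic in $\mu$. To see this, write $D_+$ as a unit times a Weierstrass polynomial $p(\sigma,\mu)$. The residue sum is then a holomorphic linear functional of $Y/D_-$ in the finite-dimensional algebra of holomorphic functions modulo $p$. Multiplication by $D_-$ on this algebra is a matrix holomorphic in $\mu$ and invertible for $\mu\ne\mu_0$.

The kernel of $\Pi_m$ is a finite sum of products of solutions of ordinary differential equations in $\theta$. These equations have analytic coefficients on $(0,\pi)$ and depend holomorphically on $(\sigma,\mu)$. So $Y$ is jointly analytic in $(\sigma,\mu,\theta)$ there, and the Laurent coefficients of $J_{\sigma_0}$ are analytic in $\theta$. Note also that terms with $m\ne0$ vanish on the axis.

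**Step 3: for real $\sigma_0$, the difference $F-F^\Pi$ is holomorphic near $(\sigma_0,\mu_0)$.** Continue the data of $\hat w$ by (3.1). Proposition 3.3 holds on an open set of real $(\sigma,\mu)$. For each $(l,m)$, its conclusion therefore persists near $\mathbb R^2$ by analytic continuation.

By complex conjugation, the labels of $(-\sigma_0,\mu_0)$ are the pairs $(-m,z)$. Let $\Pi'$ be the corresponding projection in the second variable. Removing from $\hat w$ the terms that belong to $\Pi$ leaves $(1-\Pi)(1-\Pi')\hat w$. This is holomorphic, by (3.1) and Step 2.

Thus $G$ minus these finitely many terms is holomorphic as a distribution. Cauchy's formula in $\sigma$ shows that it is holomorphic as a smooth kernel. Applying the operation in (4.2) proves the claim.

**Step 4: the continuation.** Fix a real $\mu_0$. Choose $\gamma>0$ so small that its resonances with $|\operatorname{Im}\sigma|\le\gamma$ are real. For $\mu$ near $\mu_0$, set
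$$C(\theta,\mu)=\int_{\mathbb R+i\gamma}F\,d\sigma-2\pi i\sum_{\operatorname{Im}\sigma_0=0}J_{\sigma_0}-4\pi i\sum_{\operatorname{Im}\sigma_0>0}J_{\sigma_0}.\tag{5.1}$$
The sums run over resonances of $\mu_0$ and are finite by (R2). The integral is holomorphic in $\mu$.

We check that these germs agree. Let $\mu_1$ be real and close to $\mu_0$, and lower the contour to the height used for $\mu_1$. By Step 3, crossing a resonance in the upper half-plane adds $2\pi iJ$ to the integral. This compensates the change of its weight in (5.1) from $-2\pi i$ to $-4\pi i$. Since $F$ is even, crossing the negative of a resonance in the lower half-plane adds $-2\pi iJ$. This compensates the removal of that resonance from the sums.

So (5.1) defines one meromorphic function near $\mathbb R$. For stable $\mu_0$ the sums are empty, and we recover Proposition 4.3. ∎

This proves Theorem 1(a).

## 6. A pole at negative squared mass

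Throughout this section $m=0$ and $\mu$ is real.

### 6.1 Axisymmetric resonances

A real $\sigma\ne0$ is not an axisymmetric resonance, because (2.2) gives $|\alpha|^2\ge K_3/K_2>0$.

Suppose $\operatorname{Im}\sigma>0$. In the coordinates $(t,r,\theta,\varphi)$, a resonant mode vanishes like a positive power at $r_2$ and $r_3$. The coefficient of $\Xi^2\sigma^2$ in $P$ is
$$\mathfrak w=\frac{(r^2+a^2)^2}{\Delta}-\frac{a^2\sin^2\theta}{\Delta_\theta}.$$
It is positive on $(r_2,r_3)$; for KdS this follows from $\Delta<r^2+a^2$. Integration by parts then shows that $\sigma^2$ is real. So all axisymmetric resonances in the closed upper half-plane have the form $\sigma=is$ with $s\ge0$.

Let $\xi_n(s,\mu)$, $n\ge0$, be the eigenvalues of
$$-\partial_r\Delta\partial_r+s^2\Xi^2(r^2+a^2)^2/\Delta+\mu r^2$$
on $(r_2,r_3)$, with boundary behaviour $R_2^+$ and $R_3^+$. This is the Friedrichs realization. By Sturm–Liouville theory, these eigenvalues are simple zeros of the Wronskian, indexed by the number of nodes. Hence they are real analytic in $s\ge0$, in $\mu$, and in the black hole parameters. The same is true of the eigenvalues $z_l(is,\mu)$ of the self-adjoint operator $A(is,\mu)$ on axisymmetric functions.

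The resonances are the zeros of $D_{ln}=\xi_n+z_l$. These functions increase strictly with $l$ and $n$, and $D_{00}(0,0)=0$. First-order perturbation theory gives
$$\partial_\mu D_{ln}=\langle\rho^2\rangle\ge r_2^2,\qquad\partial_sD_{ln}=2s\Xi^2\langle\mathfrak w\rangle>0\quad(s>0).\tag{6.1}$$
In particular, for $\mu>0$ there are no axisymmetric resonances with $\operatorname{Im}\sigma\ge0$. On RNdS this gives stability, by spherical symmetry.

Define $\mu_*<0$ by
$$D_{00}(\kappa_1,\mu_*)=0 .$$
It depends analytically on the black hole parameters. At $\mu_*$ the ground state has $\nu_1=1$. Every other zero $s\geq0$ of any $D_{ln}(\cdot,\mu_*)$ satisfies $s<\kappa_1$.

At a zero $s>0$ of $D_{ln}$, the derivative $\dot\alpha=\frac d{d\sigma}\alpha(\sigma,\mu,z_l(\sigma,\mu))$ is nonzero, by (6.1). By (4.3), this resonance contributes to $J$ the term
$$S_{l0}(\theta)^2\,\frac{\Xi^2K_1^2}{2\pi K_2}\,\frac{\mathfrak a}{\dot\alpha}\Big[(c_3-c_2)\frac{K_3}{K_2}\frac{\bar{\mathfrak a}}{\bar\alpha}+d_2\beta\mathfrak b\Big].\tag{6.2}$$
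This is holomorphic in $\mu$ wherever $\bar\alpha\ne0$ and no $\nu_j$ is an integer.

Near $\nu_1=1$, the Frobenius recursion gives
$$R_1^-=\frac{\mathfrak c}{1-\nu_1}R_1^++\text{holomorphic}$$
for a coefficient $\mathfrak c$. If $\nu_2\notin\mathbb Z$, then $\mathfrak a$ and $\bar{\mathfrak b}$ are holomorphic there, while
$$\mathfrak b=-\frac{\mathfrak c\,\mathfrak a}{1-\nu_1}+O(1),\qquad\bar{\mathfrak a}=-\frac{\mathfrak c\,\bar{\mathfrak b}}{1-\nu_1}+O(1).$$
Also $S_{00}$ is nonzero at $\theta=0,\pi$, and $ds/d\mu\ne0$ by (6.1). So on the axis, the ground-state term (6.2) has a simple pole at $\mu_*$, provided that at $(s,\mu)=(\kappa_1,\mu_*)$
$$\nu_2,\nu_3\notin\mathbb Z,\qquad\bar\alpha\,\mathfrak a\,\mathfrak c\ne0,\qquad(c_3-c_2)\frac{K_3}{K_2}\frac{\bar{\mathfrak b}}{\bar\alpha}+d_2\beta\mathfrak a\ne0.\tag{6.3}$$

It remains to prove (6.3) for almost every shape, and to exclude cancellation by other resonances.

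### 6.2 The limit in which the three horizons merge

Let $e_1,e_2,e_3$ be the elementary symmetric functions of $r_1,r_2,r_3$. The fourth root of $\Delta$ is $-e_1$, and
$$\frac3\Lambda-a^2=e_1^2-e_2,\qquad a^2+Q^2=\frac\Lambda3e_1e_3,\qquad 2M=\frac\Lambda3(e_1e_2-e_3).$$
In either family, these equations determine the parameters analytically from the positive roots, even when roots coincide. We parametrize shapes by
$$(r_1,r_2,r_3)=(1-\varepsilon h,\ 1,\ 1+\varepsilon),\qquad(\varepsilon,h)\in\mathcal P=\{\varepsilon,h>0,\ \varepsilon h<1\}.$$
The set $\mathcal P$ is connected.

With $r=1+\varepsilon x$, we have $\Delta=\varepsilon^3(b_0+O(\varepsilon))\Delta_0(x)$, where $b_0>0$ is a constant and
$$\Delta_0=(x+h)\,x\,(1-x).$$
Put $s=\varepsilon^2\hat s$ and $\mu=\varepsilon\hat\mu$. Then $z_0=\varepsilon\hat\mu a^2/3+O(\varepsilon^2)$. For $l=0$, equation (2.1) divided by $\varepsilon$ extends analytically to $\varepsilon=0$, where it becomes
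$$(\Delta_0R')'-\frac{q^2}{\Delta_0}R+\lambda R=0,\qquad q=\frac{\Xi(1+a^2)\hat s}{b_0},\quad\lambda=-\frac{(1+a^2/3)\hat\mu}{b_0}.\tag{6.4}$$
Let $\lambda_n(q)$ be its eigenvalues on $(0,1)$. Then $D_{0n}/\varepsilon$ extends analytically to $\varepsilon=0$, with value $b_0(\lambda_n(q)-\lambda)$.

By the implicit function theorem, $\mu_*/\varepsilon$ also extends analytically. At $\varepsilon=0$, the point $(\kappa_1,\mu_*)$ corresponds to
$$q=\tfrac12h(1+h),\qquad\lambda=\lambda_0(q)>0,\qquad(\nu_1,\nu_2,\nu_3)=(1,\,1+h,\,h).\tag{6.5}$$

**Lemma 6.1.** *Condition (6.3) holds for almost every shape.*

*Proof.* The quantities involved are quotients of real analytic functions on $\mathcal P$ that extend to $\varepsilon=0$. So it suffices to verify (6.3) at $\varepsilon=0$ for one $h\in(0,1)$. For such $h$, neither $\nu_2$ nor $\nu_3$ is an integer.

Suppose $\mathfrak a=0$. Then $R=R_2^+$ vanishes like a positive power at both ends of $(-h,0)$. Integrating (6.4) against $R$ gives
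$$\int_{-h}^0\Big(|\Delta_0|R'^2+\frac{q^2}{|\Delta_0|}R^2+\lambda R^2\Big)dx=0,$$
which is impossible. So $\mathfrak a\ne0$.

The substitution $R=e^{\pm q\int dx/\Delta_0}\psi$ turns (6.4) into
$$(\Delta_0\psi')'\pm2q\psi'+\lambda\psi=0 .$$
The upper sign produces $R_1^-$ and $R_3^-$, and the lower sign produces $R_2^-$. At $x=-h$, the first Taylor coefficient of $\psi$ is $\lambda/(h(1+h)(1-\nu_1))$. Hence $\mathfrak c=\lambda/(h(1+h))\ne0$.

At the other two points, under (6.5), the series are
$$\psi=1+\frac\lambda{h^2}x-\frac{\lambda(\lambda+2-2h)}{2h^3(1-h)}x^2+\cdots,\qquad\psi=1-\frac{\lambda}{1-h^2}(1-x)+\cdots .$$
Consequently, as $h\uparrow1$,
$$(1-h)R_2^-\to-\tfrac12\lambda^2R_2^+,\qquad(1-h)R_3^-\to-\tfrac12\lambda R_3^+ .$$
Since $\alpha=0$, we have $R_3^+=\beta R_2^+$ with $\beta$ real and nonzero, including at $h=1$. Equation (2.2) gives $\bar\beta=-1/\beta$.

Suppose $\bar\alpha=0$ for all $h\in(0,1)$. Then $R_3^-=-R_2^-/\beta$, and the two limits give $\beta^2=-\lambda<0$ at $h=1$. This is impossible, so $\bar\alpha\ne0$ for some $h\in(0,1)$.

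Finally, $\nu_2-\nu_3=1$ implies $c_2=c_3$. For this $h$, the last expression in (6.3) equals $d_2\beta\mathfrak a$, which is nonzero. ∎

**Lemma 6.2.** *For almost every shape, $0$ is not an axisymmetric resonance at $\mu_*$, and every term (6.2) with $(l,n)\ne(0,0)$ is holomorphic at $\mu_*$.*

*Proof.* We first find one shape for which
$$D_{ln}(0,\mu_*)>0\quad\text{for all }(l,n)\ne(0,0).\tag{6.6}$$
For $q=h(1+h)/2$, the test function $(x/(x+h))^{1/2}(1-x)^h$ has Rayleigh quotient $O(h)$ as $h\to0$. So $\lambda_0(q)\to0$.

On the other hand, $\Delta_0\ge\frac12\min(x,1-x)^2$ on $(0,1)$. Hardy's inequality therefore gives $\int R^2\le8\int\Delta_0R'^2$ whenever $R(\frac12)=0$. By the min–max principle, $\lambda_1(0)\ge1/8$.

Fix $h$ so small that $\lambda_0(q)<1/8$. Then $D_{01}(0,\mu_*)>0$ for small $\varepsilon$. Also $D_{10}(0,\mu_*)\to z_1(0,0)>0$ as $\varepsilon\to0$. Monotonicity in $l$ and $n$ proves (6.6).

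Now fix $(l,n)\ne(0,0)$. The analytic function $D_{ln}(0,\mu_*)$ on $\mathcal P$ is not identically zero, so its zero set is null. Since $D_{00}(0,\mu_*)<0$, this proves the first assertion.

On the open set $O=\{D_{ln}(0,\mu_*)<0\}$, the function $D_{ln}(\cdot,\mu_*)$ has a unique zero $s_{ln}\in(0,\kappa_1)$, analytic in the shape. Outside $O$ it has no positive zero. By (6.6), $O\ne\mathcal P$. Every component of $O$ therefore has a boundary point in $\mathcal P$, and $s_{ln}\to0$ at that point.

Near such a point, $0<\nu_j<1$ for all $j$. We claim that also $\bar\alpha\ne0$ there. Otherwise, along a sequence with $s_{ln}\to0$,
$$R_3^+=\beta R_2^+\quad\text{and}\quad R_3^-=\bar\beta R_2^-.$$
The solutions $R_j^+$ and $R_j^-$ have the same nonzero limit as $s\to0$. So $\beta$ and $\bar\beta$ have the same nonzero real limit. This contradicts $\beta\bar\beta=-K_3/K_2<0$.

Hence the analytic function $W^-\sin(\pi\nu_2)\sin(\pi\nu_3)$, evaluated at this resonance, does not vanish identically on any component of $O$. Off its null zero set, (6.2) is holomorphic at $\mu_*$, because $0<\nu_1<1$. Taking the countable union over $(l,n)$ finishes the proof. ∎

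## 7. Completion of the proofs

**Theorem 1(b).** Take a shape for which the conclusions of Lemmas 6.1 and 6.2 hold, and use (5.1) at $\mu_0=\mu_*$. The integral is holomorphic. On the axis, the residue terms with $m\ne0$ vanish. Among the axisymmetric terms, the ground state has a simple pole and all the others are holomorphic.

So the coefficient of $(\mu-\mu_*)^{-1}$ in $C(\theta,\mu)$ is nonzero at $\theta=0$ and $\theta=\pi$. By Proposition 5.1, this coefficient is continuous on $[0,\pi]$ and analytic on $(0,\pi)$. Its zero set $\Theta$ is therefore finite.

For $\theta\notin\Theta$, the function $C(\theta,\cdot)$ is meromorphic on a connected neighbourhood of $\mathbb R$ and has a pole. It is not identically zero, so its zeros have no real accumulation point. On RNdS, state independence and spherical symmetry make $C$ independent of $\theta$, so $\Theta$ is empty. ∎

**Theorem 1(c).** Axial rotations commute with $L$ and fix the axis. The value on the axis of $LL'$ applied to a smooth kernel therefore depends only on the kernel's average over rotations in each variable.

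By §6.1, axisymmetric solutions decay exponentially for every $\mu>0$. The construction of $w$, and the proofs of Propositions 3.2 and 4.3, thus apply to the averaged kernels. On the axis they give the limit $\int_{\mathbb R}F\,d\sigma$. This equals (5.1), because on the axis $F$ has no poles near $\mathbb R$ and all residue terms vanish. ∎

**Corollary 2.** The coefficient $C$ is a Borel function of all parameters. Indeed, it is a pointwise limit of $\Delta^2LL'(w_0-H)$, and the Cauchy problems in Lemma 3.1 can be chosen to depend continuously on the parameters, locally. Stability is also a Borel condition, since the resonances are described by zeros of countably many continuous functions.

By scaling, the vanishing of $C$ depends only on $\theta$, the shape, and $\mu r_2^2$. Fix $\mu>0$, a shape as in Theorem 1(b), and $\theta\notin\Theta$. Then $C$ vanishes for at most countably many values of $r_2$. Fubini's theorem gives the almost-everywhere statements in the coordinates $(r_1,r_2,r_3)$. The analytic change of parameters in §6.2 transfers them to $(M,Q,\Lambda)$ and $(M,a,\Lambda)$.

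Near a point of $\mathcal{CH}$ where $C\ne0$, (1.1) gives
$$|\langle T(L,L)\rangle_\Psi|\gtrsim(r-r_1)^{-2},$$
which is not integrable. In the cases stated, such points are dense in $\mathcal{CH}$. ∎
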